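# The curvature spectrum of a line bundle: a numerical converse to the Andreotti-Grauert theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on a projective manifold of any dimension, asymptotic cohomology is given exactly by Morse integrals in all degrees. To a line bundle $L$ and a polarization $A$ we attach a unique measure on $n$-tuples of "curvature eigenvalues", with totally ordered support, whose Morse integrals are the numbers $\widehat h^q(L+tA)$ for all $q$ and $t$. An explicit infimum formula recovers this measure. We deduce Minkowski type inequalities for partial ampleness thresholds and a generalization of Mumford's index theorem. The statement is numerical: on a suitable rational threefold, the sign pattern of the measure is realized by no metric, even after an arbitrary surjective base change.

**Résumé.** Nous associons à un fibré en droites sur une variété projective polarisée une mesure canonique, dont les intégrales de Morse donnent exactement la cohomologie asymptotique en tout degré. Les signes des valeurs propres ainsi obtenues ne sont pas toujours ceux d'une métrique hermitienne, même après changement de base.

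**Mathematics Subject Classification.** 14F17, 14C20, 32L10, 32F10.

**Key words.** Asymptotic cohomology, holomorphic Morse inequalities, Boij-Söderberg decomposition, partial positivity.

## 1. Main results

Let $X$ be a complex projective manifold of dimension $n$. For a line bundle $L$, written additively, put
$$\widehat h^q(L)=\limsup_{k\to\infty}\frac{n!}{k^n}h^q(X,kL),\qquad \widehat h^{\le q}(L)=\sum_{j\le q}(-1)^{q-j}\,\widehat h^j(L).$$
By [Kür06], these functions extend continuously to $\mathrm{NS}_{\mathbb R}(X)$ and are homogeneous of degree $n$. We compare them with the following functions of $n$ real variables.

**(1.1) Definition.** *Let $W=\{\lambda\in\mathbb R^n;\ \lambda_1\le\dots\le\lambda_n\}$, and let $W^\circ$ be its interior. Write $\operatorname{tr}\lambda=\sum\lambda_j$, and $\lambda+t=(\lambda_j+t)_j$ for $t\in\mathbb R$.*

(i) *The Morse integrand $m_q(\lambda)$ is $|\lambda_1\cdots\lambda_n|$ if exactly $q$ of the $\lambda_j$ are negative, and $0$ otherwise. It is continuous.*

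(ii) *We write $\lambda\le\lambda'$ if $\lambda_j\le\lambda'_j$ for all $j$. A chain is a totally ordered subset of $W$. A chain measure is a finite positive measure whose support is a compact chain.*

Let $\omega$ be a Kähler form in an ample class $A$, and let $u\in c_1(L)$ be a smooth form. Let $\nu_u$ be the image of $\omega^n$ under the map $X\to W$ given by the eigenvalues of $u$ with respect to $\omega$. The holomorphic Morse inequalities [Dem85] give
$$\widehat h^q(L+tA)\le\int_W m_q(\lambda+t)\,d\nu_u(\lambda).\tag{1.2}$$
Demailly asked whether the infimum over $u$ yields equality. He proved this for $q=0$, and in all degrees on surfaces [Dem11].

The question has a pointwise form [DPS96]. Call $L$ *$q$-ample* if, for every coherent sheaf $\mathcal F$, one has $H^j(X,\mathcal F\otimes kL)=0$ for $j>q$ and $k\gg0$. Call it *$q$-positive* if some $u\in c_1(L)$ has at least $n-q$ positive eigenvalues everywhere. Andreotti and Grauert showed that $q$-positive implies $q$-ample [AG62]. The converse holds on surfaces [Mat13] and for $q=n-1$ [Yan19]. It fails for $n/2-1<q<n-2$ [Ott12].

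Our main result is that the equality in (1.2) always holds, for all $q$ and $t$ at once, for one canonical measure in place of $\nu_u$.

**(1.3) Theorem.** *Let $L,A\in\mathrm{NS}_{\mathbb R}(X)$, with $A$ ample. There is a unique chain measure $\mu=\mu_{L,A}$ such that*
$$\widehat h^q(L+tA)=\int_W m_q(\lambda+t)\,d\mu(\lambda)\qquad\text{for all }0\le q\le n,\ t\in\mathbb R.$$
*It has mass $A^n$ and depends continuously on $(L,A)$ in the weak topology.*

We call $\mu_{L,A}$ the *curvature spectrum* of $L$ with respect to $A$. For example, on the blow-up of $\mathbb P^2$ at a point, take $L=E$ and $A=2H-E$. The spectrum is then the measure $8(1+s)^{-3}ds$ on the segment $\{(-s,1);\ 0\le s\le1\}$. In general it is computed as follows.

**(1.4) Theorem.** *For every $y\in\mathbb R$,*
$$\int_W(\operatorname{tr}\lambda-y)_+\,d\mu(\lambda)=\inf_{a\in W^\circ,\ \operatorname{tr}a<y}\ \sum_{r=1}^n\frac{\widehat h^{\le r-1}(L-a_rA)}{\prod_{l\ne r}|a_l-a_r|}.$$
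*Bounded minimizing sequences exist. If the support of $\mu$ contains a point of trace $y$, every bounded minimizing sequence converges to that point.*

The proofs have three ingredients:

(a) convergence of the sequences defining $\widehat h^q$;

(b) the Eisenbud-Schreyer decomposition of cohomology tables on $\mathbb P^n$ [ES09], which gives existence;

(c) a quantitative inequality for truncated Lagrange interpolation sums, uniform as the nodes collide, which gives (1.4) and uniqueness.

The sums in (c) are relatives of the nonnegative functionals of [ES09]. Limits of cohomology tables have been studied for other purposes in [IMW23].

A first consequence is that Morse integrals and asymptotic cohomology satisfy exactly the same universal linear inequalities along an ample direction.

**(1.5) Corollary.** *Fix $n$ and finitely many triples $(c_i,q_i,t_i)$. The inequality $\sum c_i\,\widehat h^{q_i}(L+t_iA)\ge0$ holds for all $X,L,A$ of dimension $n$ if and only if $\sum c_i\,m_{q_i}(\lambda+t_i)\ge0$ on $W$.*

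For line bundles $L$ and $A$ with $A$ ample, and $0\le q<n$, put
$$\tau_q=\sup\{t\in\mathbb Q;\ L-tA\text{ is }q\text{-ample}\}.$$
These numbers behave like lower bounds for the eigenvalues of a single curvature form. Below, $\sigma_j$ is the $j$-th elementary symmetric function.

**(1.6) Corollary.** *One has $n\,L\cdot A^{n-1}\ge(\tau_0+\dots+\tau_{n-1})A^n$. If $L$ is nef, then*
$$\binom nj L^j\cdot A^{n-j}\ge\sigma_j(\tau_0,\dots,\tau_{n-1})\,A^n\qquad(1\le j\le n).$$
*In particular $L^n\ge\tau_0\cdots\tau_{n-1}\,A^n$ for nef $L$.*

The next statement extends the asymptotic form of Mumford's index theorem on abelian varieties to all asymptotically pure manifolds (see [Bur12] for this notion).

**(1.7) Corollary.** *Suppose that, for each $t$, at most one of the numbers $\widehat h^q(L+tA)$ is nonzero. Then the polynomial $s\mapsto(L+sA)^n$ has only real roots. If $t$ is not a root, the nonzero number occurs in the degree equal to the number of roots greater than $t$, counted with multiplicity.*

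Theorem 1.3 does not produce a metric, and it does not prove Demailly's equality. Our last result shows that the signs in the spectrum cannot in general be realized pointwise by curvature, whatever modification or covering is allowed.

**(1.8) Theorem.** *There is a smooth rational threefold $X$ with a $1$-ample line bundle $L$ having the following property. For every surjective holomorphic map $\rho:X'\to X$ from a compact connected complex manifold, the curvature of every smooth hermitian metric on $\rho^*L$ has at least two negative eigenvalues at some point. On the other hand, $\lambda_2>0$ on the support of $\mu_{L,A}$ for every ample line bundle $A$.*

**(1.9) Remark.** Ottem's obstruction is topological, whereas ours is the maximum principle. Related gaps between ampleness and curvature occur in the counterexamples to Griffiths' conjecture [DX26], [OAI26].

## 2. Convergence of the normalized cohomology

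The following fact is stated in [Dem11, §1]. We need it in all degrees and include a proof, modelled on the Frobenius estimates of Hilbert-Kunz theory [Mon83].

**(2.1) Lemma.** *For every line bundle $L$, the sequence $f(k)=k^{-n}h^q(X,kL)$ converges.*

*Proof.* We use the standard bound
$$h^q(D,aL+bA)\le C(1+|a|+|b|)^{\dim D}\qquad(a,b\in\mathbb Z)\tag{2.2}$$
for two line bundles on a projective scheme $D$. It is proved by induction on $\dim D$, writing $L$ and $A$ as differences of very ample divisors avoiding the associated points. Only finitely many exact sequences, and their twists, occur in this induction. So by generic flatness, (2.2) holds with a single constant on the fibers of a family, over a dense open subset of the base.

Choose a finite morphism $\pi:X\to\mathbb P^n$. It is flat. Put $A=\pi^*\mathcal O(1)$ and $E_k=\pi_*(kL)$. Let $\Delta\ne0$ be the discriminant of the trace form of $\pi_*\mathcal O_X$, a homogeneous polynomial of some degree $\delta$. Let $D=\pi^*\{\Delta=0\}$.

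Spread these data out over a finitely generated subring $R\subset\mathbb C$. Localize $R$ so that the fibers of $X$ are smooth, $\pi$ is finite and flat, $\Delta$ is nonzero on each fiber, and (2.2) is uniform on the fibers of $D$.

Consider a closed fiber of characteristic $p$, and let $F$ be the Frobenius of $\mathbb P^n$. Raising sections to the $p$-th power defines a map $F^*E_k\to E_{pk}$. Trivialize $L$ over the preimage of a local ring of $\mathbb P^n$. The matrix $M$ of this map expresses the elements $e_i^p$ in a basis $(e_i)$ of $\pi_*\mathcal O_X$. Since $\operatorname{Tr}(e_i^pe_j^p)=\operatorname{Tr}(e_ie_j)^p$, we have $(\det M)^2\Delta=\Delta^p$. Hence the map is injective and its image contains $\Delta^pE_{pk}$. On this fiber we get
$$h^q(E_{pk})\le h^q(F^*E_k)+\sum_{j=0}^{p-1}h^q(D,pkL-j\delta A)\le h^q(F^*E_k)+Cp^nk^{n-1}.$$
The bundle $F_*\mathcal O$ is a sum of $p^n$ line bundles $\mathcal O(-i)$ with $0\le i\le n$. By the projection formula,
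$$h^q(F^*E_k)\le p^n\max_{0\le i\le n}h^q(E_k(-i)).$$

Now fix $k$. Over a dense open subset of $\operatorname{Spec}R$, the numbers $h^q(E_k(-i))$ equal their values over $\mathbb C$. These values are at most $h^q(X,kL)+Ck^{n-1}$, by (2.2) on a divisor in $|A|$. The open subset has closed points of every sufficiently large characteristic. By upper semicontinuity of $h^q(E_{pk})$ we obtain, over $\mathbb C$,
$$f(pk)\le f(k)+C/k\qquad\text{for all large primes }p,$$
with $C$ independent of $k$.

Again by (2.2), $|h^q(X,(m+1)L)-h^q(X,mL)|\le Cm^{n-1}$. Since the ratio of consecutive primes tends to $1$, it follows that $\limsup f\le f(k)+C/k$ for every $k$. Thus $\limsup f\le\liminf f$. $\square$

## 3. Construction of the spectrum

In our notation, the existence part of [ES09, Theorem 0.5] reads as follows. The supernatural table with root sequence $z_1>\dots>z_n$ is proportional to $(q,d)\mapsto m_q(\zeta+d)$, where $\zeta_j=-z_j$.

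**(3.1) Theorem** (Eisenbud-Schreyer). *For every vector bundle $E$ on $\mathbb P^n$ there is a chain measure $\nu$ supported in $W^\circ\cap\mathbb Z^n$ such that*
$$n!\,h^q(\mathbb P^n,E(d))=\int_Wm_q(\zeta+d)\,d\nu(\zeta)\qquad(0\le q\le n,\ d\in\mathbb Z).$$

Letting $d\to+\infty$ shows that the mass of $\nu$ is the rank of $E$.

Suppose first that $L$ and $A$ are rational classes. Multiplying both by the same positive integer, we may assume that $L$ is a line bundle and that $A=\pi^*\mathcal O(1)$ for a finite map $\pi:X\to\mathbb P^n$. Apply (3.1) to the vector bundle $\pi_*(kL)$, which has rank $A^n$. Call the resulting measure $\nu_k$, and let $\mu_k$ be its image under $\zeta\mapsto\zeta/k$. Then
$$\frac{n!}{k^n}h^q(X,kL+dA)=\int_Wm_q(\lambda+d/k)\,d\mu_k(\lambda).\tag{3.2}$$

The supports of the $\mu_k$ are uniformly bounded. Indeed, choose an integer $c$ with $cA\pm L$ ample. For large $k$, Kodaira's vanishing theorem shows that the left side of (3.2) is zero if $q>0$ and $d\ge ck$, and also if $q<n$ and $d\le-ck$. Let $\zeta\in\operatorname{Supp}\nu_k$. One of the $n+1$ integers $d\in[ck,ck+n]$ satisfies $\prod(\zeta_j+d)\ne0$, and then $\zeta_1+d>0$. So $\zeta_1>-ck-n$. In the same way $\zeta_n<ck+n$.

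Let $\mu$ be a weak limit of a subsequence of $(\mu_{j!})_j$. Comparable pairs form a closed subset of $W\times W$. This set carries every $\mu_k\otimes\mu_k$, hence also $\mu\otimes\mu$. So $\mu$ is a chain measure of mass $A^n$. For rational $t$, take $d=kt$ in (3.2) and use Lemma 2.1. This gives the formula of Theorem 1.3, which extends to real $t$ by continuity.

For real classes, approximate $(L,A)$ by rational pairs. The same $c$ works for all nearby pairs, so the corresponding measures are supported in $[-c,c]^n$. By continuity of $\widehat h^q$, every weak limit is a chain measure satisfying the formula for $(L,A)$. Once uniqueness is known, this argument also proves continuous dependence. $\square$

## 4. Proof of the infimum formula and of uniqueness

For $a\in W^\circ$ and $\lambda\in W$ put
$$T_r=\frac{\prod_j(\lambda_j-a_r)}{\prod_{l\ne r}(a_l-a_r)},\qquad H_a^+(\lambda)=\sum_{r:\ \lambda_r>a_r}T_r,\qquad H_a^-(\lambda)=-\sum_{r:\ \lambda_r<a_r}T_r.$$
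The sum $\sum_{j<r}(-1)^jm_j(\lambda-a_r)$ equals $\prod_j(\lambda_j-a_r)$ if $\lambda_r>a_r$, and is zero otherwise. The denominator of $T_r$ has sign $(-1)^{r-1}$. Hence every measure $\mu$ satisfying the formula of Theorem 1.3 satisfies
$$\int_WH_a^+\,d\mu=\sum_{r=1}^n\frac{\widehat h^{\le r-1}(L-a_rA)}{\prod_{l\ne r}|a_l-a_r|}.\tag{4.1}$$

Summing the residues of $\prod_j(z-\lambda_j)/(z-a_j)$ gives $H_a^+-H_a^-=\operatorname{tr}\lambda-\operatorname{tr}a$. Therefore
$$H_a^+(\lambda)=(\operatorname{tr}\lambda-\operatorname{tr}a)_++R_a(\lambda),\qquad R_a:=\min(H_a^+,H_a^-).\tag{4.2}$$
We will compare the remainder $R_a$ with the continuous function
$$\kappa(\lambda,a)=\min\Big(\max_r(\lambda_r-a_r)_+,\ \max_r(a_r-\lambda_r)_+\Big),$$
which vanishes exactly when $\lambda$ and $a$ are comparable.

**(4.3) Lemma.** *If all coordinates of $\lambda\in W$ and $a\in W^\circ$ lie in an interval of length $B>0$, then $R_a(\lambda)\ge B^{1-n}\kappa(\lambda,a)^n$.*

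*Proof.* We work with a larger family of sums. Take nodes $x_0<\dots<x_N$, real numbers $\lambda_1,\dots,\lambda_m$ in any order, and an integer $e\ge0$. Put $i(x)=\#\{j;\ \lambda_j<x\}$ and
$$F_e(\lambda;x)=(-1)^e\sum_{r:\ r-i(x_r)\ge e}\ \frac{\prod_j(\lambda_j-x_r)}{\prod_{l\ne r}(x_l-x_r)}.$$
The sum is $0$ if there are no nodes. For $m=n$ and $N=n-1$ we have $H_a^+(\lambda)=F_0(\lambda;a)$.

*Step 1: $F_e\ge0$ when $m=0$.* In this case $F_0=1$ if $N=0$, and $F_0=0$ otherwise. Also $F_e=0$ for $e>N$. For $1\le e\le N$, the recursion for divided differences gives
$$(x_N-x_0)\,F_e(\emptyset;x_0,\dots,x_N)=F_e(\emptyset;x_0,\dots,x_{N-1})+F_{e-1}(\emptyset;x_1,\dots,x_N).$$
We conclude by induction on $N$.

*Step 2: $F_e\ge0$ in general.* Let $\lambda'=(\lambda_1,\dots,\lambda_{m-1})$ and regard $F_e$ as a function of $\lambda_m$. The term of index $r$ can enter or leave the sum only at $\lambda_m=x_r$, where it vanishes. So this function is continuous, and affine on each interval cut out by the nodes. It has three further properties:

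- Its value at $\lambda_m=x_s$ is $F_e(\lambda';x\smallsetminus x_s)$. Indeed the factors $x_s-x_r$ cancel, and for $r>s$ both $r$ and $i(x_r)$ drop by one.
- Its slope for $\lambda_m>x_N$ is $F_e(\lambda';x)$.
- Its slope for $\lambda_m<x_0$ is $-F_{e+1}(\lambda';x)$.

Induction on $m$ now gives $F_e(\lambda;x)\ge\min_sF_e(\lambda';x\smallsetminus x_s)\ge0$. The same inequality shows that
$$F_0(\lambda;x)\ge1\qquad\text{if }m=N.\tag{4.4}$$

*Step 3: if $\delta=\lambda_r-a_r>0$, then $H_a^+(\lambda)\ge B^{1-n}\delta^n$.* We use induction on $n$ and apply Step 2 to the variable $\lambda_n$. Note that $\delta\le B$.

If $r=n$, the slope to the right of $a_n$ is at least $1$ by (4.4). So $H_a^+(\lambda)\ge\delta$.

If $r<n$, the values at the nodes $a_s$ with $s>r$ are $H^+_{a\smallsetminus a_s}(\lambda')$. By induction they are at least $b=B^{2-n}\delta^{n-1}$. The value at $a_r$ and the slope to the right of $a_n$ are nonnegative. Since $\lambda_n\ge a_r+\delta$, we get $H_a^+(\lambda)\ge b\delta/B$, as claimed.

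Finally, the reflection $\lambda\mapsto(-\lambda_n,\dots,-\lambda_1)$, applied to both $\lambda$ and $a$, exchanges $H^+$ and $H^-$. This gives the corresponding bound for $H_a^-$, and the lemma follows. $\square$

A chain may run along the boundary of $W$, where $R_a$ is not defined. We separate equal coordinates at very different scales. For $a\in W$ and $0<\varepsilon<1/2$, put
$$\varepsilon_r=\varepsilon^{2^{n-r}},\qquad a^\varepsilon=(a_r+\varepsilon_r)_r\in W^\circ.$$
Then $\varepsilon_r\le\varepsilon_{r+1}/2$ and $\varepsilon_r=\varepsilon\prod_{l>r}\varepsilon_l$.

**(4.5) Lemma.** *One has $R_{a^\varepsilon}(\lambda)=O(\varepsilon)$, uniformly on every bounded set of points $\lambda$ comparable with $a$.*

*Proof.* If $\lambda\le a$, then $H^+_{a^\varepsilon}(\lambda)=0$. Suppose $\lambda\ge a$, and consider a term $T_r$ of $H^-_{a^\varepsilon}(\lambda)$. Then $a_r\le\lambda_r<a_r^\varepsilon$, so $|\lambda_r-a_r^\varepsilon|\le\varepsilon_r$. For $l<r$ we have
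$$|\lambda_l-a_r^\varepsilon|\le a_r^\varepsilon-a_l\le2(a_r^\varepsilon-a_l^\varepsilon).$$
For $l>r$ the factor $|\lambda_l-a_r^\varepsilon|$ is bounded and $a_l^\varepsilon-a_r^\varepsilon\ge\varepsilon_l/2$. Hence
$$|T_r|\le C\,\varepsilon_r\Big/\prod_{l>r}\varepsilon_l=C\varepsilon.\qquad\square$$

*Proof of Theorem 1.4.* Let $\mu$ be any chain measure satisfying the formula of Theorem 1.3, and put $\Phi(y)=\int(\operatorname{tr}\lambda-y)_+\,d\mu$. By (4.1) and (4.2), the quantity to be minimized is
$$\Phi(\operatorname{tr}a)+\int_WR_a\,d\mu.\tag{4.6}$$
Since $\Phi$ is nonincreasing and $R_a\ge0$, it is at least $\Phi(y)$ when $\operatorname{tr}a<y$.

The trace is injective on any chain. Fill the gaps of $\operatorname{Supp}\mu$ with segments, and add half-lines of direction $\pm(1,\dots,1)$ at the two ends. We obtain a chain $\Gamma\supset\operatorname{Supp}\mu$ which the trace maps bijectively onto $\mathbb R$. Take $a\in\Gamma$ of trace $y'<y$. By Lemma 4.5, the value of (4.6) at $a^\varepsilon$ tends to $\Phi(y')$ as $\varepsilon\to0$. Letting $y'\to y$ proves the formula and produces a bounded minimizing sequence.

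Now suppose that $\lambda^0\in\operatorname{Supp}\mu$ has trace $y$. Let $a\in W$ be a cluster point of a bounded minimizing sequence. By (4.6) and Lemma 4.3,
$$\operatorname{tr}a\le y,\qquad\Phi(\operatorname{tr}a)=\Phi(y),\qquad\int_W\kappa(\lambda,a)^n\,d\mu(\lambda)=0.$$
Every neighborhood of $\lambda^0$ has positive mass, so $\Phi(y')>\Phi(y)$ for $y'<y$. Thus $\operatorname{tr}a=y$. The vanishing of the integral shows that $a$ is comparable with $\lambda^0$. Comparable points of equal trace coincide, so $a=\lambda^0$. $\square$

*End of the proof of Theorem 1.3.* The minimization problem of Theorem 1.4 involves only asymptotic cohomology. It determines $\Phi$, hence the image $\Phi''$ of $\mu$ under the trace. For each $y$ in the support of $\Phi''$, it also determines the point of $\operatorname{Supp}\mu$ with trace $y$. Therefore it determines $\mu$. $\square$

## 5. Proof of the corollaries

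*Proof of Corollary 1.5.* Sufficiency follows by integrating against $\mu_{L,A}$. For necessity, take $X=(\mathbb P^1)^n$, $A=(1,\dots,1)$ and $L=\lambda$. The Künneth formula gives $\widehat h^q(L+tA)=n!\,m_q(\lambda+t)$. $\square$

Taking the alternating sum over $q$ in Theorem 1.3 and using Riemann-Roch, we get
$$(L+tA)^n=\int_W\prod_j(\lambda_j+t)\,d\mu,\qquad\binom njL^j\cdot A^{n-j}=\int_W\sigma_j(\lambda)\,d\mu.\tag{5.1}$$

*Proof of Corollary 1.6.* The $q$-ample cone is open and stable under adding ample classes [Tot13, Theorem 8.3]. Hence $\widehat h^j(L-tA)=0$ for $j>q$ and rational $t<\tau_q$.

Suppose that a point $\lambda\in\operatorname{Supp}\mu$ has $\lambda_{q+1}<\tau_q$. Choose a rational $t\in(\lambda_{q+1},\tau_q)$ different from all its coordinates. For some $j>q$, the function $m_j(\,\cdot-t)$ is positive near $\lambda$. This gives $\widehat h^j(L-tA)>0$, a contradiction. Therefore
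$$\lambda_{q+1}\ge\tau_q\quad\text{on }\operatorname{Supp}\mu.\tag{5.2}$$
Insert this in (5.1). If $L$ is nef, all $\tau_q$ are nonnegative, and each $\sigma_j$ is increasing on the positive orthant. $\square$

*Proof of Corollary 1.7.* Suppose that the support contains points $\lambda,\lambda'$ with $\lambda_r<\lambda'_r$ for some $r$. Choose $t\in(\lambda_r,\lambda'_r)$ different from all their coordinates. Then $\lambda-t$ has at least $r$ negative coordinates and $\lambda'-t$ has fewer. So $L-tA$ has nonzero asymptotic cohomology in two degrees, contrary to the hypothesis.

Thus $\mu$ is concentrated at one point $\lambda$. By (5.1), the roots are the numbers $-\lambda_j$. The last assertion follows from Theorem 1.3. $\square$

## 6. A threefold on which no metric realizes the signs of the spectrum

We prove Theorem 1.8. We blow up many disjoint curves. Their contributions to $H^2$ add up and are all zero, while neighborhoods of the curves cover the manifold and force negative curvature. We write $dd^c=\frac{i}{2\pi}\partial\overline\partial$.

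*One curve.* Let $Y=\mathbb P^1\times\mathbb P^2$ and $P=\mathcal O(6,1)$. Let $Z\subset Y$ be the graph of a smooth conic $\gamma:\mathbb P^1\to\mathbb P^2$. Its normal bundle is $\gamma^*T_{\mathbb P^2}=\mathcal O(3)^{\oplus2}$. The blow-up of $Z$ is
$$X_0=\{(t,x,\ell);\ \ell\text{ is a line through }x\text{ and }\gamma(t)\},$$
and its exceptional divisor is $G\simeq Z\times\mathbb P^1$.

Forgetting $t$ defines a finite map $f$ from $X_0$ to the flag manifold $\mathbb F=\{(x,\ell);\ x\in\ell\}$. We have $f^*\mathcal O_{\mathbb F}(1,0)=\mathcal O(0,1)$ and $f^*\mathcal O_{\mathbb F}(0,1)=\mathcal O(2,1)-G$. Hence
$$L_0:=P-3G=f^*\mathcal O_{\mathbb F}(-2,3).$$
The eigenvalues of the invariant curvature form of $\mathcal O_{\mathbb F}(a,b)$ have the signs of $a$, $b$ and $a+b$. So $\mathcal O_{\mathbb F}(-2,3)$ is $1$-positive, hence $1$-ample. Since $f$ is finite, $L_0$ is $1$-ample.

On the curves $Z\times\{\mathrm{pt}\}\subset G$, the degree of $L_0$ is $8-9=-1$. Choose a product metric on $L_0|_G$ with negative curvature along these curves. Extend it to $X_0$ and multiply it by $e^{C|s_G|^2}$, where $s_G$ is the canonical section of $\mathcal O(G)$. For large $C$, the curvature $v$ has at least two negative eigenvalues at each point of $G$. The same then holds on a neighborhood $V$ of $G$.

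Fix an $SU(3)$-invariant form $\theta\in c_1(P)$. On $Y\smallsetminus Z$ we have $v=\theta+dd^cw$, where $w-3\log|s_G|^2$ is smooth on $X_0$. After adding a constant to $w$, we may assume that $\{w\le0\}\subset V$. The set $U=\{w<0\}\cup Z$ is an open neighborhood of $Z$ in $Y$.

*Many curves.* The group $SU(3)$ is transitive on $\mathbb P^2$, so finitely many translates $g_iU$ cover $Y$. This remains true after small changes of the $g_i$. The elements $g$ with $gZ\cap Z\ne\emptyset$ form a closed set of real codimension at least $2$. We can therefore make the curves $Z_i=g_iZ$ pairwise disjoint.

Let $X$ be the blow-up of $Y$ along all the $Z_i$, with exceptional divisors $G_i$, and put
$$L=P-3\sum_iG_i.$$

*The bundle $L$ is $1$-ample.* Every coherent sheaf has a left resolution by sums of line bundles. So it suffices to prove that $H^j(X,kL+N)=0$ for $j\ge2$ and $k\gg0$, for each line bundle $N$.

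Write $kL+N=P_k-\sum m_iG_i$, with $P_k$ a line bundle on $Y$. For large $k$, all $m_i$ are positive and $P_k$ has no higher cohomology. Since the curves are disjoint, for $j\ge2$ we get
$$H^j(X,kL+N)\simeq\bigoplus_iH^{j-1}\big(Y,P_k\otimes\mathcal O_Y/\mathcal I_{Z_i}^{m_i}\big)\simeq\bigoplus_iH^j\big(\mathrm{Bl}_{Z_i}Y,\ P_k-m_iG_i\big).$$
The right side vanishes for large $k$, because $L_0$ is $1$-ample. By openness of the $1$-ample cone, $\tau_1>0$. So (5.2) gives $\lambda_2>0$ on the support of the spectrum.

*The maximum principle.* Put $w_i=w\circ g_i^{-1}$. The form $v_i=\theta+dd^cw_i$ extends smoothly to $X$. Let $K_i$ be the closure in $X$ of the set of points outside $\bigcup G_j$ where $w_i=\min_jw_j$.

The compact set $K_i$ does not meet $G_j$ for $j\ne i$. Also $w_i\le0$ on $K_i$, since the sets $g_jU$ cover $Y$. Thus $v_i$ has at least two negative eigenvalues at every point of $K_i$.

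Now let $\rho:X'\to X$ be surjective, and let $u$ be the curvature of a smooth metric on $\rho^*L$. Outside the preimages of the $G_j$, we can write $u=\rho^*\theta+dd^c\varphi$, where $\varphi-\sum_jw_j\circ\rho$ is smooth on $X'$. In particular each $\varphi-w_i\circ\rho$ is bounded above.

Choose a divisor $D=\{s=0\}$ in $X$ containing all the $G_j$ and the critical values of $\rho$. Fix a metric on $\mathcal O(D)$, with curvature $\Theta$. Choose $\varepsilon>0$ so small that, for every $i$, the form $v_i+\varepsilon\Theta$ still has two negative eigenvalues on $K_i$. The function
$$\max_i(\varphi-w_i\circ\rho)+\varepsilon\log|s\circ\rho|^2$$
attains its maximum at a point $x'\notin\rho^{-1}(D)$. If $i$ realizes the inner maximum at $x'$, then $\rho(x')\in K_i$. The smooth function with this index has a local maximum at $x'$, so
$$u\le\rho^*(v_i+\varepsilon\Theta)\quad\text{at }x'.$$
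Since $d\rho$ is surjective at $x'$, the form $u$ has at least two negative eigenvalues there. $\square$
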